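# Uniform Sobolev inequalities and endpoint eigenfunction bounds under a lower Ricci bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the uniform Sobolev inequality, and Sogge's spectral cluster bounds with no loss, with constants depending only on the dimension and on lower bounds for the Ricci curvature and the injectivity radius. Earlier results require two-sided bounds on the sectional curvature. We also show that the injectivity radius cannot be replaced by the volume, even for metrics whose Ricci curvature tends to zero. The proof controls exact solutions of the eikonal equation through the Raychaudhuri equation, as in Szeftel's work on rough Einstein metrics. The error of the resulting parametrix is critical at every frequency, and it is summed by means of the fractal restriction theorem of Du and Zhang.

## 1. Introduction

Let $(M,g)$ be a smooth complete Riemannian manifold of dimension $n\ge2$. We study the Helmholtz equation
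$$(\Delta+\zeta^2)u=f. \tag{1.1}$$
Set
$$p=\frac{2(n+1)}{n-1},\qquad \sigma(q)=\max\Big\{\frac{n-1}2\Big(\frac12-\frac1q\Big),\ n\Big(\frac12-\frac1q\Big)-\frac12\Big\}.$$
On a closed manifold, Sogge [So] proved that spectral clusters of frequency $\lambda$ grow at most like $\lambda^{\sigma(q)}$ in $L^q$. Dos Santos Ferreira, Kenig and Salo [DKS] proved a Sobolev inequality for (1.1) which is uniform in $\zeta$, extending [KRS].

A basic question is which geometric quantities control the constants. Two-sided sectional curvature bounds suffice in the absence of collapse, by work of Donnelly [Do] for $q=\infty$ and of Chen and Smith [CS], [Sm3] in general. We show that it is enough to assume
$$\mathrm{Ric}\ge-Kg,\qquad \mathrm{inj}(M)\ge i_0>0. \tag{1.2}$$

**Theorem 1.1.** *Assume (1.2). Let $p\le q\le 2n/(n-2)$, $q<\infty$. There is $C=C(n,q,K,i_0)$ such that*
$$\|(\Delta+\zeta^2)^{-1}\|_{L^{q'}\to L^q}\le C|\zeta|^{2\sigma(q)-1}\qquad\text{for }\operatorname{Im}\zeta\ge1. \tag{1.3}$$
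*In particular, if $n\ge3$, then $\|u\|_{L^{2n/(n-2)}}\le C\|(\Delta+\zeta^2)u\|_{L^{2n/(n+2)}}$ for all such $\zeta$ and all $u\in C_c^\infty(M)$.*

**Theorem 1.2.** *Assume (1.2). There is $C=C(n,K,i_0)$ such that, for $\lambda\ge1$ and $2\le q\le\infty$,*
$$\|1_{[\lambda,\lambda+1]}(\sqrt{-\Delta})\|_{L^2\to L^q}\le C\lambda^{\sigma(q)}. \tag{1.4}$$
*Moreover, $\|e^{it\sqrt{-\Delta}}f\|_{L^p([0,1]\times M)}\le C\|f\|_{H^{1/2}}$.*

The constants in [Sm3] depend on the sectional curvature, the diameter and the volume. That formulation does not extend to Ricci curvature.

**Theorem 1.3.** *Let $n\ge4$. There are smooth metrics $g_j$ on the torus $\mathbb T^n$, converging to the flat metric in $W^{2,r}$ for every $r<\infty$, with $\|\mathrm{Ric}(g_j)\|_{L^\infty}\to0$, for which the best constant in (1.4) tends to infinity for each $2<q\le p$.*

**Remark 1.4.** The exponents in (1.4) are sharp [So]. The estimates hold for $C^{1,1}$ metrics [Sm1] and fail for $C^{1,\alpha}$ metrics with $\alpha<1$ [SS]. For Lipschitz metrics, which is the regularity we obtain from (1.2), a fixed power of $\lambda$ is lost in general [Sm2], [KST]. For manifolds of bounded geometry, see [HSTZ].

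**Remark 1.5.** By [Sm2], the metrics $g_j$ satisfy (1.4) uniformly if an arbitrarily small power of $\lambda$ is lost. The lossless estimate therefore detects focusing of geodesics that estimates with a loss do not see.

Our starting point is the method of Szeftel [Sz], which builds on Klainerman and Rodnianski [KR]. One uses exact solutions of the eikonal equation and estimates them through their structure equations. The trace of the second fundamental form $\chi$ is bounded, $\chi$ is square integrable along every ray, and the normal is Lipschitz in the direction parameter. No pointwise bound on $\chi$ is required. The proof of Theorems 1.1 and 1.2 has three steps.

- **A.** *Derive these bounds from (1.2), using the Raychaudhuri equation and the Bianchi identity.*
- **B.** *Use the resulting phases to build a parametrix for the metric smoothed at scale $\lambda^{-1/2}$.*
- **C.** *Control the error due to the remaining frequencies of the metric.*

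The main difficulty is Step C. The integral of the Ricci curvature along geodesics gives the same bound for each dyadic frequency $\mu\in[\lambda^{1/2},\lambda]$, so the sum diverges. We gain a power of $\min(\mu\lambda^{-1/2},\lambda/\mu)$, because the curvature can be large only on sparse sets, where waves cannot concentrate by [DZ].

Several tools come from elsewhere. The comparison argument of section 4.1 goes back to [AC], [Br], [DW]. For wave packets on rough backgrounds see [Sm1], [ST], [KT], and for errors integrable along the flow see [MMT]. Functions of bounded 2-variation are used as in [KT], [HHK]. The weighted estimate in Step C is of Mizohata–Takeuchi type, for which see [CIW].

Section 2 states the local results and section 3 collects analytic tools. Steps A, B and C occupy sections 4, 5 and 6. Theorems 1.1 and 1.2 are proved in section 7, and Theorem 1.3 in section 8.

## 2. Main results

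### 2.1 Normalization

Put $d=n-1$. We fix in turn small constants $\delta$, $\varepsilon\le\delta^3$ and $\eta\le\varepsilon^2$, depending only on $n$. We then take $\lambda$ large and put $\ell=\lambda^{-1/2}$. Implicit constants are independent of these parameters, except that they may depend on $\delta$ when we write $\lesssim_\delta$. Throughout, $0\le\vartheta\le1$ is a smooth radial function, equal to $1$ on the unit ball $B_1$ and supported in $B_2$.

After multiplying $g$ by a large constant, we may assume
$$\mathrm{Ric}\ge-\eta^2g,\qquad\mathrm{inj}(M)\ge\eta^{-1}. \tag{2.1}$$

**Lemma 2.1.** *Every point is the origin of a harmonic chart containing $B_{10}$ in which*
$$|g-\mathrm{Id}|+|\partial g|\le\varepsilon. \tag{2.2}$$

We work in such a chart. Thus $\Delta=g^{ab}\partial_a\partial_b$, and
$$g^{ab}\partial_a\partial_bg_{ij}=-2\mathrm{Ric}_{ij}+O(|\partial g|^2). \tag{2.3}$$

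### 2.2 Geometry of the foliations by distance spheres

Write $X=(t,x)\in\mathbb R\times\mathbb R^d$ and $I=[-\delta,\delta]$. For $y\in\mathbb R^d$ with $|y|\le60\delta$, let
$$r_y(X)=\operatorname{dist}(X,(-1,-y)),\qquad N_y=\nabla r_y.$$
A *ray with parameter $y$* is an integral curve of $N_y$, written $\gamma(t)=(t,x(t))$, $t\in I$. We consider only rays with $|y|\le25\delta$ which meet $\{|x|\le25\delta\}$. Put
$$m_\gamma(t)=1+\ell^{-1}\operatorname*{osc}_{B(\gamma(t),20\ell)}\partial r_y.$$
With $\vartheta_0(X)=\vartheta(X/3)$, define positive quadratic forms on $\mathbb R^n$ by
$$\mathcal R=\vartheta_0\mathrm{Ric}+\varepsilon\,\mathrm{Id},\qquad\mathcal R_\mu=\omega_\mu*\mathcal R,\qquad\omega_\mu(X)=\mu^n\langle\mu X\rangle^{-n-2}.$$

**Theorem 2.2.** *On $B_{1/2}$, the difference $e=r_y-|X+(1,y)|$ satisfies*
$$|e|+|\partial_{X,y}e|+|\partial_X\partial_ye|\lesssim\varepsilon, \tag{2.4}$$
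*and*
$$[\partial r_y]_{C^{1/2}}\lesssim1,\qquad[\partial r_y-\partial r_{y'}]_{C^{1/2}}\lesssim|y-y'|^{1/2}. \tag{2.5}$$
*The ray with parameter $y$ and $x(s)=a$ satisfies*
$$\dot x=O(\delta),\qquad\partial_ax(t)=\mathrm{Id}+O(\delta),\qquad\partial_yx(t)=(t-s)(\mathrm{Id}+O(\delta)). \tag{2.6}$$
*For every ray, every $\mu\ge1$ and every $r\le1$,*
$$\int_Im_\gamma^2\,dt\lesssim\delta,\qquad\int_I\mathcal R_\mu(N_y,N_y)(\gamma(t))\,dt\lesssim\varepsilon, \tag{2.7}$$
$$|\mathcal R_\mu|\lesssim\varepsilon\mu,\qquad\int_{B(X,r)}|\mathcal R_\mu|\lesssim\varepsilon r^d. \tag{2.8}$$

In particular $m_\gamma^2\lesssim\ell^{-1}$, and any two rays satisfy
$$|x(t)-x'(t)|\le2|x(s)-x'(s)|+2|t-s||y-y'|. \tag{2.9}$$

### 2.3 The first order equation

In operators on Euclidean space, $g$ stands for $\mathrm{Id}+\vartheta_0(g-\mathrm{Id})$. For $G$ near $\mathrm{Id}$ and $|\xi|\le1/4$, let $b(G,\xi)$ be the positive number such that $\Xi=(b,\xi)$ satisfies $G^{-1}(\Xi,\Xi)=1$. Extend $b$ to a smooth real function with compact support in $\xi$. Then
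$$\partial_tr_y=b(g,\partial_xr_y),\qquad\dot x=-\partial_\xi b(g,\partial_xr_y),\qquad\partial_Gb\cdot h=\frac{h(v,v)}{2v^0},\quad v=G^{-1}\Xi. \tag{2.10}$$
Let $\Pi=\vartheta(x/\delta)\,\vartheta(D_x/(\delta\lambda))\,\vartheta(x/\delta)$.

**Theorem 2.3.** *Suppose that $v\in C(I;L^2(\mathbb R^d))$, $v(-\delta)=0$, and*
$$(\partial_t-i\lambda b(g,D_x/\lambda))v=G_1+\Pi G_2.$$
*Then $\|\Pi v\|_{L^p(I\times\mathbb R^d)}\lesssim_\delta\lambda^{1/p}E$, where*
$$E=\|v\|_{L^2}+\|G_1\|_{L^2}+\lambda^{1/p}\|G_2\|_{L^{p'}}+\lambda^n\|v-\Pi v\|_{L^\infty L^2}+\lambda^{-n}\|v\|_{L^\infty L^2}.$$

## 3. Calculus inequalities

### 3.1 Symbols with Lipschitz coefficients

If $a(G,\Xi)$ is smooth and compactly supported in $\Xi$, then
$$a(g,D/\lambda)v(X)=\int\check a(g(X),w)\,v(X-w/\lambda)\,dw, \tag{3.1}$$
with $\check a$ Schwartz in $w$. By Young's inequality these operators satisfy the Bernstein inequalities. Since $g$ is Lipschitz, they compose by multiplication of symbols and commute with Lipschitz functions, up to errors $O(\lambda^{-1})$ on $L^2$. The same holds for operators in $x$ alone.

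### 3.2 Functions of bounded 2-variation

For a right-continuous function $c$ from $I$ to a Hilbert space, put
$$\|c\|_{V^2}^2=\sup_t\|c(t)\|^2+\sup_{t_0<\dots<t_j}\sum_i\|c(t_{i+1})-c(t_i)\|^2.$$

**Lemma 3.1.** *If $\|c\|_{V^2}\le1$, then $c=\sum_{j\ge0}c_j$, where $c_j$ is a step function with $O(4^j)$ steps and $\sup\|c_j\|\lesssim2^{-j}$.*

### 3.3 A weighted estimate for the Schrödinger equation

We use the case $\alpha=d$ of [DZ, Corollary 1.7]. Let $\mathcal X$ be a union of lattice unit cubes in a ball of radius $R\ge1$ in $\mathbb R^{1+d}$. Suppose that each ball of radius $r\ge1$ contains at most $\Gamma r^d$ of them. If $\hat f$ is supported in the unit ball, then for every $\kappa>0$,
$$\|e^{it\Delta}f\|_{L^2(\mathcal X)}\le C_\kappa\Gamma^{1/n}R^{d/(2n)+\kappa}\|f\|_{L^2}. \tag{3.2}$$

**Lemma 3.2.** *Let $W\ge0$ on $[0,R]\times\mathbb R^d$ satisfy $\int_QW\le\Gamma r^d$ for all cubes $Q$ of side $r\in[1,R]$. Let $\mathsf M$ be a real symmetric matrix with $|\mathsf M+\mathrm{Id}|\le1/2$. If $(\partial_t+\frac i2\mathsf M^{ab}\partial_a\partial_b)v=F$, then*
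$$\int W|v|^2\lesssim\Gamma R^{1-\frac1{2n}}\big(\|v(0)\|_{H^n}+\|F\|_{L^1H^n}\big)^2.$$

Both lemmas are proved in Appendix A.

## 4. Regularity of the phase

Here we prove Lemma 2.1 and Theorem 2.2.

### 4.1 The Raychaudhuri equation

Let $\gamma$ be any unit speed geodesic, and let $r_\pm$ be the distance from $\gamma(\pm1/(3\eta))$. The sum $r_++r_-$ is minimal along $\gamma$, so Laplacian comparison gives
$$-C\eta\le-\Delta r_+\le\Delta r_-\le C\eta\qquad\text{on }\gamma([0,10]).$$
The restriction $\chi$ of $\nabla^2r_-$ to $\dot\gamma^\perp$ satisfies $(\operatorname{tr}\chi)'+|\chi|^2=-\mathrm{Ric}(\dot\gamma,\dot\gamma)$. Integrating and using (2.1), we obtain
$$\sup_{[0,10]}|\operatorname{tr}\chi|+\int_0^{10}\big(|\chi|^2+|\mathrm{Ric}(\dot\gamma,\dot\gamma)|\big)\lesssim\eta. \tag{4.1}$$

In a parallel frame, solve $A'=\chi A$ with $A(0)=\mathrm{Id}$. Then $A=\mathrm{Id}+O(\sqrt\eta)$. The Jacobi tensor with $J(0)=0$ and $J'(0)=\mathrm{Id}$ is $J(s)=A(s)\int_0^s(A^TA)^{-1}$. Hence, for $0<s\le10$,
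$$J=s(\mathrm{Id}+O(\sqrt\eta)),\qquad\nabla^2\operatorname{dist}(\gamma(0),\cdot)=J'J^{-1}=\chi+O(1/s). \tag{4.2}$$

Put $P=\mathrm{Ric}+\eta^2g\ge0$. Integrate (4.1) over the geodesic segments of length $r\le1$ starting in a ball of radius $2r$. By invariance of the Liouville measure,
$$\int_{B(X,r)}\operatorname{tr}P\lesssim\eta r^{d}. \tag{4.3}$$

### 4.2 Proof of Lemma 2.1

Consider first a harmonic chart on $B_1$ with $|g-\mathrm{Id}|\le a_0$ and $|\partial g|\le a_1$, where $a_0,a_1$ are small. We claim that
$$|\partial g(0)|\lesssim a_0+a_1^2+\eta. \tag{4.4}$$

Let $r$ be the distance from $0$. The geodesic equation gives $\nabla r=X/|X|+O(a_0+a_1)$. Polar coordinates and (4.1), (4.2) give
$$\int_{B_{1/2}}P(\nabla r,\nabla r)|X|^{1-n}\lesssim\eta.$$
By the Bianchi identity, $P-\frac12(\operatorname{tr}P)g$ is divergence free. Test it against the vector field $\vartheta(4X)|X|^{1-n}X$, which produces no boundary term at $0$. With $\mathcal J=\int\vartheta(4X)|X|^{1-n}\operatorname{tr}P$, we find
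$$\tfrac12\mathcal J\le(n-1)\int_{B_{1/2}}P(\nabla r,\nabla r)|X|^{1-n}+C(a_0+a_1)\mathcal J+C\int_{B_{1/2}}\operatorname{tr}P.$$
Thus $\mathcal J\lesssim\eta$. By (2.3),
$$g^{ab}(0)\partial_a\partial_bg=-2\mathrm{Ric}+O(a_1^2)+\partial_a\big((g^{ab}(0)-g^{ab})\partial_bg\big).$$
Integrate against $\vartheta(4X)\partial\Phi$, where $\Phi$ is the fundamental solution of the operator on the left. Since $|\partial\Phi|+|X||\partial^2\Phi|\lesssim|X|^{1-n}$, we obtain (4.4).

The theorem of Anderson and Cheeger [AC] states that, under (1.2), there are harmonic charts of a uniform size in which $g$ is as close to $\mathrm{Id}$ in $C^0$ as we wish. So for small $\eta$ we have a harmonic chart on $\overline B_{20}$ with $|g-\mathrm{Id}|\le\varepsilon^2$.

Let $X$ maximize $(20-|X|)|\partial g(X)|$, and suppose that the maximum exceeds $\varepsilon$. Rescale the ball of center $X$ and radius $\varepsilon/(2|\partial g(X)|)$ to unit size. Then $|\partial g|\le\varepsilon$ on $B_1$, $|\partial g(0)|=\varepsilon/2$, and (2.1) holds with $10\eta$. This contradicts (4.4). ∎

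### 4.3 Proof of Theorem 2.2

By (2.2), geodesics are $O(\varepsilon)$-close in $C^1$ to straight lines, and parallel transport is $\mathrm{Id}+O(\varepsilon)$. The mixed second derivative of the distance, taken at the two ends of a geodesic, is $-J^{-1}$ on normal vectors and vanishes on tangent vectors. Hence (4.2) gives (2.4), even on $B_{3/4}$.

The derivatives in (2.6) are projections along the ray of Jacobi fields vanishing at $(-1,-y)$ and at $(s,a)$ respectively. So (2.6) follows from (4.2) and (2.4).

By (4.1) and (4.2), $|\Delta r_y|\lesssim1$ on $B_{3/4}$. The operator $\Delta$ annihilates affine functions $l$. The interior $W^{2,2n}$ estimate therefore gives
$$r^{1/2}[\partial f]_{C^{1/2}(B(X,r))}\lesssim r\|\Delta f\|_{L^\infty(B(X,2r))}+r^{-1-n/2}\inf_l\|f-l\|_{L^2(B(X,2r))}. \tag{4.5}$$
Take $f=r_y$ with $r=1/8$, and then $f=r_y-r_{y'}$ with $r=|y-y'|$. In the second case $|\partial f|\lesssim r$, which also handles points more than $r$ apart. This proves (2.5).

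Let $\mathcal T_r\subset B_{1/2}$ be the $r$-neighborhood of a ray. By (4.2), polar coordinates at $(-1,-y)$ give, for $F\ge0$,
$$\int_{\mathcal T_r}F\lesssim r^d\sup_{\gamma'}\int_{\gamma'\cap B_{1/2}}F, \tag{4.6}$$
where $\gamma'$ runs over the radial geodesics. By (4.5) and Poincaré's inequality, $m_\gamma(t)^2$ is controlled by $1$ plus the mean of $|\partial^2r_y|^2$ on $B(\gamma(t),40\ell)$. Apply (4.6) to $F=1_{|t|\le2\delta}|\partial^2r_y|^2$. Its integral along each $\gamma'$ is $O(\delta)$ by (4.1) and (4.2). This gives the first bound in (2.7).

Summing (4.3) over dyadic annuli gives (2.8), and also
$$\int\omega_\mu(X-X')|X-X'||\mathcal R(X')|\,dX'\lesssim\varepsilon. \tag{4.7}$$
For $X$ on a ray, positivity and (2.5) give
$$\mathcal R(X')(N_y(X),N_y(X))\lesssim1_{B_{1/2}}\mathcal R(N_y,N_y)(X')+|X-X'||\mathcal R(X')|.$$
The second term is controlled by (4.7). For the first, note that
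$$\int_I\omega_\mu(\gamma(t)-X')\,dt\lesssim\mu^d\langle\mu\operatorname{dist}(X',\gamma)\rangle^{-d-2},$$
and use (4.6) and (4.1) with $r=2^j/\mu$. This proves the second bound in (2.7). ∎

## 5. Parametrix for the smoothed equation

### 5.1 The smoothed phase

For $|t|\le2\delta$ and $x,y\in\mathbb R^d$, put $\phi^0=1+t+\frac12|x+y|^2$ and
$$\phi_y=\phi^0+\vartheta\big(\tfrac x{30\delta}\big)\vartheta\big(\tfrac y{30\delta}\big)(r_y-\phi^0).$$
Choose a real $\rho\in C_c^\infty(B_1)$ on $\mathbb R^n$ with $\hat\rho=1+O(|\Xi|^{n+6})$. Let $\varphi_y$ and $\bar g$ be the convolutions of $\phi_y$ and $g$ with $\ell^{-n}\rho(X/\ell)$.

We write $O_\ell(A)$ for a function $f$ such that $|(\ell\partial_x)^\alpha f|\le C_\alpha A$ for all $\alpha$. By (2.4),
$$\partial_x\varphi_y=x+y+O_\ell(\delta^2),\qquad\partial_x\partial_y\varphi_y=\mathrm{Id}+O_\ell(\delta). \tag{5.1}$$

Let $X_0$ lie on a ray, let $|y|\le25\delta$, and suppose that $\partial r_y$ oscillates by $O(\ell m)$ on $B(X_0,20\ell)$, where $1\le m\lesssim\ell^{-1}$. Then, on $B(X_0,19\ell)$,
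$$(\bar g,\partial_x\varphi_y)=(g,\partial_xr_y)(X_0)+O_\ell(\ell m),\qquad\partial_t\varphi_y-b(\bar g,\partial_x\varphi_y)=O_\ell(\ell^2m^2). \tag{5.2}$$
To see the second estimate, expand $b$ in (2.10) to first order at $(g,\partial_xr_y)(X_0)$. The affine part commutes with convolution, and the remainder is quadratic.

### 5.2 Wave packets

Fix $T\in[\lambda^{-1},1]$, and put $\ell_T=T^{1/2}\ell$ and $\Lambda=\lambda\ell_T$. For $z=(a,y)\in\mathbb R^{2d}$ let
$$|z|=\max(|a|,|y|),\qquad dz=(\lambda/2\pi)^d\,da\,dy,\qquad\mathsf d(z,z')=1+\frac{|a-a'|}{\ell_T}+\Lambda|y-y'|.$$
Let $1_j$ be the indicator of $\mathcal Z_j=\{|z|\le j\delta\}$, and put $\nu=100n$. Kernels of size $O(\mathsf d^{-\nu})$ are bounded on $L^2(dz)$ and are stable under composition. An operator is *negligible* if its $L^2$ norm is $\lesssim_\delta\Lambda^{-10n}$. For example, a kernel of size $O(\mathsf d^{-\nu})$ is negligible between $\mathcal Z_j$ and the complement of $\mathcal Z_{j+1/2}$.

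At a fixed time $t$, a *bump of size $A$ at $z$* is a function $e^{i\lambda\varphi_y}f$ with
$$|(\ell_T\partial_x)^\alpha f|\le C_{\alpha,j}A\,\ell_T^{-d/2}\langle(x-a)/\ell_T\rangle^{-j}\qquad\text{for all }\alpha,j.$$
By (5.1) and integration by parts, bumps $f_z,f_{z'}$ of size $1$ have inner product $O(\mathsf d(z,z')^{-\nu})$. Schur's test gives
$$\Big\|\int c(z)f_z\,dz\Big\|_{L^2}\lesssim\|c\|_{L^2}. \tag{5.3}$$
Fix a real $\psi\in C_c^\infty(B_1)$ on $\mathbb R^d$ with $\|\psi\|_{L^2}=1$, and define
$$\psi_z=e^{i\lambda\varphi_y(t,x)}\ell_T^{-d/2}\psi((x-a)/\ell_T),\qquad S_tc=\int c(z)\psi_z\,dz.$$

**Lemma 5.1.** *There is an operator $H_t$ such that $S_tH_tS_t^*=\mathrm{Id}$ and $H_t-\mathrm{Id}$ has kernel $O(\mathsf d^{-\nu})$. Moreover, $(1-1_5)S_t^*\Pi$ is negligible.*

The proof is given in Appendix B.

### 5.3 Propagation of the packets

Define a bounded self-adjoint operator by
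$$b_0(t)v(x)=\lambda\int\check b\big(\bar g(t,x-\tfrac w{2\lambda}),w\big)\,v(x-w/\lambda)\,dw,$$
and let $U(t,s)$ be the unitary propagator of $\partial_t-ib_0$.

Fix $s\in I$ and let $J=\{t\in I:|t-s|\le2\delta T\}$. For $z=(a,y)\in\mathcal Z_{20}$, let $\gamma_z=(t,x_z(t))$ be the ray with parameter $y$ and $x_z(s)=a$. Write $m_z=m_{\gamma_z}$ and $z^t=(x_z(t),y)$, and put
$$P_tc=\int_{\mathcal Z_{20}}c(z)\psi_{z^t}\,dz.$$
For $t\in J$, (2.6) shows that $z\mapsto z^t$ moves points by $O(\delta^2)$, has Jacobian $1+O(\delta)$, and preserves $\mathsf d$ up to constants.

**Lemma 5.2.** *The function $e_z=(\partial_t-ib_0)\psi_{z^t}$ is a bump of size $T^{-1}+m_z(t)^2$ at $z^t$.*

**Proof.** Write $\psi_{z^t}=e^{i\lambda\varphi_y}\Psi$. In the integral defining $b_0\psi_{z^t}$, make three replacements:

- replace $\bar g(t,x-w/2\lambda)$ by $\bar g(t,x)$;
- replace $\varphi_y(t,x-w/\lambda)$ by its first order Taylor polynomial at $x$;
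- do the same for $\Psi(x-w/\lambda)$.

On the segments involved, $\partial_x^2\varphi_y=O_\ell(m_z+|w|)$. This follows from (5.2) if $|w|\le\lambda^{1/2}$, and from (5.1) otherwise. Since $\check b$ is Schwartz, the three errors are bumps of sizes $1$, $m_z$ and $T^{-1}$. What remains of $e^{-i\lambda\varphi_y}e_z$ is
$$i\lambda\big(\partial_t\varphi_y-b(\bar g,\partial_x\varphi_y)\big)\Psi-\big(\dot x_z+\partial_\xi b(\bar g,\partial_x\varphi_y)\big)\cdot\partial_x\Psi.$$
By (2.10) and (5.2), these terms have sizes $m_z^2$ and $T^{-1/2}m_z$. ∎

**Proposition 5.3.** *For $t\in J$ there is an operator $B(t)=\mathrm{Id}+B'(t)$ on $L^2(\mathcal Z_{20})$, with $B'(s)=0$ and*
$$\int_J|\partial_tB'(t,z,z')|\,dt\lesssim\mathsf d(z,z')^{-\nu}, \tag{5.4}$$
*such that $U(t,s)S_s1_{10}-P_tB(t)1_{10}$ is negligible.*

**Proof.** Put $\mathcal E_tc=\int_{\mathcal Z_{20}}c(z)e_z\,dz$ and
$$Q_tv(z)=\det(\partial_ax_z(t))\,(H_tS_t^*v)(z^t).$$
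By Lemmas 5.1 and 5.2, the kernel of $Q_t\mathcal E_t$ is $O((T^{-1}+m_{z'}^2)\mathsf d(z,z')^{-\nu})$. By (2.7), the integral of its modulus over $J$ is $O(\delta\,\mathsf d^{-\nu})$. For small $\delta$, the Picard series for
$$\partial_tB=-Q_t\mathcal E_tB,\qquad B(s)=\mathrm{Id},$$
therefore converges and gives (5.4). We have
$$(\partial_t-ib_0)P_tB1_{10}=(\mathrm{Id}-P_tQ_t)\mathcal E_tB1_{10}=S_t1_{\mathcal O}H_tS_t^*\mathcal E_tB1_{10},$$
where $\mathcal O$ is the complement of the image of $\mathcal Z_{20}$ under $z\mapsto z^t$. This set does not meet $\mathcal Z_{19}$. Since $|J|(T^{-1}+m_z^2)\lesssim\Lambda^2$, Schur's test shows that the norm of the right side has time integral $\lesssim_\delta\Lambda^{-10n}$. Duhamel's formula finishes the proof. ∎

### 5.4 The Strichartz estimate

**Corollary 5.4.** *For $s\in I$ and $f\in V^2(I;L^2)$,*
$$\|\Pi U(t,s)f(t)\|_{L^p(I\times\mathbb R^d)}\lesssim_\delta\lambda^{1/p}\|f\|_{V^2}.$$

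**Proof.** We first show that
$$\|\Pi U(t,s)\Pi\|_{L^1\to L^\infty}\lesssim_\delta(\lambda/|t-s|)^{d/2}. \tag{5.5}$$
Take $T=|t-s|/(2\delta)$. If $T<\lambda^{-1}$, use Bernstein's inequality.

Otherwise, let $v_{x'}$ be $\Pi$ applied to the Dirac mass at $x'$. Then $\|v_{x'}\|_{L^2}\lesssim\lambda^{d/2}$ and
$$|S_s^*v_{x'}(z)|\lesssim_\delta\ell_T^{-d/2}\langle(a-x')/\ell_T\rangle^{-n}.$$
The operators $H_s$ and $B(t)$ preserve this bound. Lemma 5.1 and Proposition 5.3 give
$$|\langle U(t,s)v_{x'},v_x\rangle|\lesssim_\delta\ell_T^{-d}\int_{\mathcal Z_{20}}\Big\langle\frac{a-x'}{\ell_T}\Big\rangle^{-n}\Big\langle\frac{x_z(t)-x}{\ell_T}\Big\rangle^{-n}dz+\lambda^d\Lambda^{-10n}.$$
By (2.6), the integral is $\lesssim(\lambda\ell_T^2/|t-s|)^d\lesssim_\delta1$. This proves (5.5).

Interpolation with the $L^2$ bound, the Hardy–Littlewood–Sobolev inequality and the $TT^*$ argument give the corollary for constant $f$. In general, apply Lemma 3.1. The $j$-th step function contributes a factor $(4^j2^{-jp})^{1/p}$, which is summable. ∎

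## 6. Control of the error term

From now on $T=1$ and $s=-\delta$. For functions on $I\times\mathcal Z_{20}$, define
$$\|c\|_{\mathcal Y}^2=\int\|c(\cdot,z)\|_{V^2}^2\,dz.$$
This norm dominates $\|c\|_{V^2(I;L^2)}$. By (5.4) and Schur's test, $B(t)$ and $1_{10}H_s1_{10}$ are bounded on $\mathcal Y$.

Since $|g-\bar g|\lesssim\varepsilon\ell$, Taylor's formula and (3.1) give
$$\lambda b(g,D_x/\lambda)=b_0+V+O_{L^2\to L^2}(1),\qquad V=\lambda(g-\bar g)\cdot(\partial_Gb)(\bar g,D_x/\lambda). \tag{6.1}$$
The norm of $V$ on $L^2$ may be as large as $\varepsilon\lambda^{1/2}$. This section proves that $V$ is nevertheless perturbative.

**Proposition 6.1.** *For $c,c'\in\mathcal Y$,*
$$\Big|\int_I\langle VP_tc(t),P_tc'(t)\rangle\,dt\Big|\lesssim\varepsilon\|c\|_{\mathcal Y}\|c'\|_{\mathcal Y}.$$

### 6.1 Decomposition of the metric

Write $g-\bar g=\sum h_\mu$, using a smooth Littlewood–Paley decomposition on $\mathbb R^n$ with $\mu=2^j/\ell$, $j\ge0$. The piece $h_\mu$ has Fourier support in $|\Xi|\le2\mu$, and the first piece contains all low frequencies.

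**Lemma 6.2.** *For every point $X$ and vector $v$, $|h_\mu(X)(v,v)|\lesssim\mu^{-2}\mathcal R_\mu(X)(v,v)$.*

**Proof.** Let $h=\vartheta_0(g-\mathrm{Id})(v,v)$, formed with the original metric. Extend the original coefficients $g^{ab}$ from $B_6$ to $\mathbb R^n$, keeping (2.2) up to a constant. By (2.3),
$$|\partial_a(g^{ab}\partial_bh)|\lesssim\mathcal R(v,v).$$
The multiplier producing $h_\mu$, rescaled by $\mu$, is uniformly smooth and compactly supported, and vanishes to order $n+6$ at $0$. Dividing it by $-g^{ab}(X)\Xi_a\Xi_b$, we obtain
$$\mu^2h_\mu(X)(v,v)=\int\Psi(X-X')\,g^{ab}(X)\partial_a\partial_bh(X')\,dX',$$
where $|\Psi|+\mu^{-1}|\partial\Psi|\lesssim\omega_\mu$. Replace the operator acting on $h$ by $\partial_ag^{ab}\partial_b$. After one integration by parts, the error is $O(\varepsilon^2|v|^2)$, which is dominated by $\mathcal R_\mu(v,v)$. ∎

### 6.2 A weighted estimate on a block

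Fix $\mu\le\lambda$ and put
$$k=\mu\ell,\qquad\theta=\mu/\lambda=k\ell,\qquad A_\mu=\min(k,\theta^{-1}).$$
Partition $\mathcal Z_{20}$ into *blocks* $\mathcal B$ by a grid of cubes of diameter $\theta$. For each block, choose a parameter $y_{\mathcal B}$ occurring in it and define
$$W_{\mathcal B}=k^{-2}\mathcal R_\mu(N_{y_{\mathcal B}},N_{y_{\mathcal B}})+\mu^{-1}|\mathcal R_\mu|.$$
Since $k^{-2}\theta=\mu^{-1}$, positivity gives
$$k^{-2}\mathcal R_\mu(v,v)\lesssim W_{\mathcal B}\qquad\text{whenever }|v-N_{y_{\mathcal B}}|^2\lesssim\theta. \tag{6.2}$$
In particular, blocks at distance $O(\theta)$ have comparable weights.

**Lemma 6.3.** *There is $\kappa=\kappa(n)>0$ such that, if $c$ is supported in $I\times\mathcal B$, then*
$$\int_{I\times\mathbb R^d}W_{\mathcal B}|P_tc(t)|^2\lesssim\varepsilon A_\mu^{-\kappa}\|c\|_{\mathcal Y}^2.$$

**Proof.** In the first four steps, $c$ is independent of $t$.

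*Step 1: localization.* Put $R=A_\mu^{1/(n+2)}$ and $\tau=Rk^{-2}$. Divide $I$ into $O(1/\tau)$ intervals $J$ of length at most $\tau$, with left endpoints $t_J$. For each $J$, divide $\mathcal B$ into classes $\mathcal C$ according to the position of $x_z(t_J)$ in a grid of cubes of diameter $\ell$. Since $\tau\theta\le\ell$, (2.9) shows that the functions $P_t(1_{\mathcal C}c)$ have boundedly overlapping supports for $t\in J$.

Choose $z_*=(a_*,y_*)\in\mathcal C$ which minimizes $\int_Jm_z^2$ up to a factor $2$. Write $x_*$ and $m$ for $x_{z_*}$ and $m_{z_*}$, and put
$$\Omega=1+\Big(R\int_Jm^2\Big)^{1/2}.$$
Then $k\int_Jm\le\Omega$, and $P_t(1_{\mathcal C}c)$ is supported in $|x-x_*(t)|\le5\ell$.

*Step 2: reduction to constant coefficients.* Let $\mathsf M=\partial_\xi^2b(g,\partial_xr_{y_*})$, evaluated at $(t_J,x_*(t_J))$. Thus $\mathsf M=-\mathrm{Id}+O(\delta)$. Set
$$\mathcal L=\partial_t+\dot x_*\cdot\partial_x+\frac i{2\lambda}\mathsf M^{ab}\partial_a\partial_b.$$
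For $z\in\mathcal C$, let $F=\varphi_y-\varphi_{y_*}$, so that $\partial_xF=O_\ell(\theta)$. By (2.5), $\partial r_y$ oscillates by $O(\ell(m+k^{1/2}))$ on $B((t,x_*(t)),20\ell)$. By the geodesic equation, $(g,\partial_xr_{y_*})$ varies by $O(\tau)$ along the reference ray during $J$. Subtract the equations (5.2) for $y$ and $y_*$, and expand $b$ to second order. This gives
$$\partial_tF+\dot x_*\cdot\partial_xF-\tfrac12\mathsf M(\partial_xF,\partial_xF)=O_\ell\big(\ell m\theta+\tau\theta^2+\theta^3+\ell^2(m^2+k)\big).$$
We also have $\partial_x^2F=O_\ell(k)$ and $|\dot x_z-\dot x_*|\lesssim\ell(k+m)$. Hence $e^{i\lambda\varphi_{y_*}}\mathcal L(e^{-i\lambda\varphi_{y_*}}\psi_{z^t})$ is a bump at $z^t$ of size
$$\mathfrak n(t)=km+m^2+k^2(\tau+\theta).$$
Since $R\tau\le1$ and $R\theta\le1$, we have $\int_J\mathfrak n\lesssim\Omega$.

Let $u=e^{-i\lambda\varphi_{y_*}}P_t(1_{\mathcal C}c)$. Applying $\mu^{-1}\partial_x$ preserves the bounds above, because $\lambda\theta=\mu$. So (5.3) gives, for $|\alpha|\le n$,
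$$\|(\mu^{-1}\partial_x)^\alpha u(t_J)\|_{L^2}+\|(\mu^{-1}\partial_x)^\alpha\mathcal Lu\|_{L^1(J;L^2)}\lesssim\Omega\|c\|_{L^2(\mathcal C)}. \tag{6.3}$$
In the variables $t'=k^2(t-t_J)$ and $x'=\mu(x-x_*(t))$, the operator $k^{-2}\mathcal L$ is that of Lemma 3.2.

*Step 3: the weight.* Restrict $W_{\mathcal B}$ to the region $t\in J$, $|x-x_*(t)|\le5\ell$. We claim that, for a cube $Q$ of side $r\in[1,R]$ in the new variables,
$$\int_QW_{\mathcal B}\,dx'dt'\lesssim\varepsilon\Omega^dr^d. \tag{6.4}$$
By (6.2) we may take $y_{\mathcal B}=y_*$.

A ray with parameter $y_*$ which meets the region stays within $10\ell$ of $x_*$, and has relative velocity $O(\ell m)$. During $J$ it thus moves by $O(\Omega)$ in the variable $x'$. The rays meeting $Q$ therefore have a cross-section of measure $O((\Omega r/\mu)^d)$ in the original variables. Since $dx'dt'=\mu^dk^2dx\,dt$, (2.6) and (2.7) give (6.4) for the first term of $W_{\mathcal B}$.

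In the original variables, $Q$ is covered by $O(\mu k^{-2})$ balls of radius $r/\mu$. So (2.8) gives (6.4) for the second term.

*Step 4: summation.* Lemma 3.2, (6.3) and (6.4) yield
$$\int_{J\times\mathbb R^d}W_{\mathcal B}|P_t(1_{\mathcal C}c)|^2\lesssim\varepsilon\tau R^{-\frac1{2n}}\Omega^{d+2}\|c\|_{L^2(\mathcal C)}^2.$$
By (2.7) and the choice of $z_*$, we have $\Omega^{d+2}\lesssim1+R^{n+1}\int_Jm_z^2$ for every $z\in\mathcal C$. For each fixed $z$,
$$\sum_J\tau\Big(1+R^{n+1}\int_Jm_z^2\Big)\lesssim1+R^{n+2}k^{-2}\lesssim1.$$
Summing over $\mathcal C$ and $J$, we obtain
$$\int W_{\mathcal B}|P_tc|^2\lesssim\varepsilon R^{-\frac1{2n}}\|c\|_{L^2}^2. \tag{6.5}$$

*Step 5: time-dependent coefficients.* By (2.8), $W_{\mathcal B}\lesssim\varepsilon/\theta$. Also, the packets of $\mathcal B$ lie within $O(\theta)=O(k^2/\mu)$ of a ray $\gamma$ with parameter $y_{\mathcal B}$. The definition of $\omega_\mu$ gives
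$$\mathcal R_\mu(X)\lesssim\langle\mu(X-X')\rangle^{n+2}\mathcal R_\mu(X') \tag{6.6}$$
as quadratic forms. With (2.5) and (6.2), this bounds $W_{\mathcal B}$ on the support of the packets by $Ck^{2n+4}W_{\mathcal B}(\gamma(t))$. The integral of $W_{\mathcal B}$ along $\gamma$ is $O(\varepsilon)$. Taking the better of these two bounds, we get
$$\int W_{\mathcal B}|P_tc(t)|^2\lesssim\varepsilon A_\mu^{2n+4}\sup_t\|c(t)\|_{L^2}^2. \tag{6.7}$$

Now let $\|c\|_{\mathcal Y}=1$ and apply Lemma 3.1 in $L^2(\mathcal B)$. By (6.5) and (6.7),
$$\int W_{\mathcal B}|P_tc_j(t)|^2\lesssim\varepsilon\min\big(R^{-\frac1{2n}},\,4^{-j}A_\mu^{2n+4}\big).$$
Summing the square roots costs a factor $O(\log(2A_\mu))$. The lemma follows with $\kappa=1/(4n(n+2))$. ∎

### 6.3 Proof of Proposition 6.1

Put $\beta_y=\partial_Gb(\bar g,\partial_x\varphi_y)$. By (3.1) and (5.1), the function $(\partial_Gb)(\bar g,D_x/\lambda)\psi_{z^t}-\beta_y\psi_{z^t}$ is a bump of size $\ell$. Its contribution is acceptable by (5.3), since $\lambda\ell|g-\bar g|\lesssim\varepsilon$. It remains to sum the bilinear forms with kernels
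$$\mathcal K_\mu(t,z,z')=\lambda\int(h_\mu\cdot\beta_y)\,\psi_{z^t}\overline{\psi_{z'^t}}\,dx.$$
Since $|h_\mu|\lesssim\varepsilon/\mu$, (5.3) also handles the sum over $\mu>\lambda$. Fix $\mu\le\lambda$.

*Blocks $\mathcal B,\mathcal B'$ at distance at most $100\theta$.* For $z\in\mathcal B$, write $\beta_y=\beta_{y_{\mathcal B}}+O_\ell(\theta)$. By (2.10), (5.2), (6.2) and Lemma 6.2,
$$\lambda|h_\mu\cdot\beta_{y_{\mathcal B}}|\lesssim W_{\mathcal B},\qquad\lambda\theta|h_\mu|\lesssim\mu^{-1}|\mathcal R_\mu|\lesssim(\varepsilon W_{\mathcal B'})^{1/2}.$$
For the first part of $\beta_y$, apply Lemma 6.3 to both factors. For the second, apply (5.3) to the first factor and Lemma 6.3 to the other. The pair of blocks contributes at most
$$C\varepsilon A_\mu^{-\kappa/2}\|1_{\mathcal B}c\|_{\mathcal Y}\|1_{\mathcal B'}c'\|_{\mathcal Y}.$$
Each block has boundedly many such neighbors, so we may sum by Cauchy–Schwarz.

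*The remaining pairs.* If the supports of the two packets meet, (2.9) gives $|y-y'|=|z-z'|>100\theta$. By the Fourier support of $h_\mu$, we may apply $\vartheta(D_x/2\mu)$ to the product of the other factors. For $f=O_\ell(1)$ and every $j$, nonstationary phase and (5.1) give
$$\big|\vartheta(D_x/2\mu)\big(f\psi_{z^t}\overline{\psi_{z'^t}}\big)\big|\le C_j\,\mathsf d(z,z')^{-j}\ell^{-d}\langle(x-x_z(t))/\ell\rangle^{-j}.$$
Write $\beta_y=\partial_Gb(g,\partial_xr_y)(\gamma_z(t))+O_\ell(\ell m_z)$, and use (2.10), Lemma 6.2 and (6.6). Powers of $k$ are absorbed because $k\le\mathsf d(z,z')$. We obtain
$$|\mathcal K_\mu(t,z,z')|\lesssim k^{-1}\mathsf d(z,z')^{-\nu}\big(\mathcal R_\mu(N_y,N_y)(\gamma_z(t))+\varepsilon m_z(t)\big).$$
Integrate in $t$ using (2.7), and apply Schur's test to $\sup_t|c|$ and $\sup_t|c'|$. These pairs contribute $O(\varepsilon k^{-1})\|c\|_{\mathcal Y}\|c'\|_{\mathcal Y}$.

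Finally, $\sum_{\mu\le\lambda}(A_\mu^{-\kappa/2}+k^{-1})\lesssim1$ uniformly in $\lambda$. ∎

## 7. Estimates for the Helmholtz equation

### 7.1 Proof of Theorem 2.3

By (6.1), $(\partial_t-ib_0)v=G$, where $G=iVv+G_1'+\Pi G_2$ and $\|G_1'\|_{L^1L^2}\lesssim E$. Put
$$f(t)=U(s,t)v(t),\qquad c(t)=1_{10}S_s^*f(t).$$
Write $\equiv$ for equality up to an error $\lesssim_\delta\lambda^{-n}E$ in $L^\infty L^2$. Lemma 5.1 gives $v\equiv S_t1_6H_tS_t^*\Pi v$. Proposition 5.3, applied from $t$ back to $s$, then gives $(1-1_8)S_s^*f\equiv0$. Therefore, with $\tilde c=1_{10}H_sc$,
$$v\equiv U(t,s)S_s\tilde c(t)\equiv P_tB(t)\tilde c(t). \tag{7.1}$$

We have $c(s)=0$ and $\partial_tc=1_{10}S_s^*U(s,t)G$. In particular, $\|c\|_{\mathcal Y}$ is finite. For each $z$, choose measurably a rational partition which realizes half of the squared 2-variation of $c(\cdot,z)$. On each interval of that partition, let $c'(t,z)$ be the corresponding increment of $c$, and let $c'$ vanish elsewhere. Then $\|c'\|_{\mathcal Y}\lesssim\|c\|_{\mathcal Y}$, and
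$$\|c\|_{\mathcal Y}^2\lesssim\int_I\langle\partial_tc,c'\rangle\,dt=\int_I\langle G,U(t,s)S_sc'(t)\rangle\,dt.$$

Estimate the term with $G_1'$ by (5.3), and the term with $G_2$ by Corollary 5.4. For $Vv$, use (7.1) and Propositions 5.3 and 6.1. This gives
$$\|c\|_{\mathcal Y}\lesssim_\delta\varepsilon\|c\|_{\mathcal Y}+E.$$
For small $\varepsilon$ we conclude that $\|c\|_{\mathcal Y}\lesssim_\delta E$. The theorem follows from (7.1), Corollary 5.4 and Bernstein's inequality. ∎

### 7.2 An a priori inequality

Let $q$ be as in Theorem 1.1, put $\sigma=\sigma(q)$, and let $\|u\|_{H^1_\lambda}=\|u\|_{L^2}+\lambda^{-1}\|\nabla u\|_{L^2}$. We claim that $(\Delta+\lambda^2)u=F_1+F_2$ implies
$$\|u\|_{L^q}\le C\lambda^\sigma\big(\|u\|_{H^1_\lambda}+\lambda^{-1}\|F_1\|_{L^2}+\lambda^{\sigma-1}\|F_2\|_{L^{q'}}\big). \tag{7.2}$$
Since $q'\le2\le q$, a covering with bounded overlap reduces this to an estimate on $B_{\delta/4}$ in terms of norms on $B_2$. Let $E_0$ be the bracket in (7.2), with norms taken on $B_2$. Put $u_0=\vartheta(X)u$ and $L=\partial_ag^{ab}\partial_b+\lambda^2$. Then
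$$Lu_0=\vartheta F_2+O_{L^2}(\lambda E_0).$$

Choose a finite smooth partition $1=\sum_{j\ge0}a_j(\Xi)$. Here $a_0$ vanishes within $\delta/4$ of the unit sphere, and every other $a_j$ is supported in a ball of radius $\delta/2$ centered on the sphere. Put $A_j=a_j(D/\lambda)$.

As maps from $H^1_\lambda$ to its dual, $[L,A_0]$ has norm $\lesssim_\delta\lambda$, and $L$ differs from its Euclidean counterpart by $O(\varepsilon\lambda^2)$. Ellipticity gives
$$\|A_0u_0\|_{H^1_\lambda}\lesssim_\delta\lambda^{-1}E_0+\lambda^{-2}\|\vartheta F_2\|_{H^{-1}_\lambda}.$$
The embedding $H^1_\lambda\subset L^q$ has norm $O(\lambda^{\sigma+1/2})$. Using it and its dual, we get $\|A_0u_0\|_{L^q}\le C\lambda^\sigma E_0$.

For $j\ge1$, rotate the chart so that $a_j$ is supported near $(1,0)$. There we can factor
$$\Xi_0-b(G,\xi)=e(G,\Xi)\big(1-G^{-1}(\Xi,\Xi)\big),$$
with $e$ smooth and compactly supported in $\Xi=(\Xi_0,\xi)$. Let $A=\vartheta(4X/\delta)A_j$ and $v=Au_0$. By section 3.1,
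$$(\partial_t-i\lambda b(g,D_x/\lambda))v=i\lambda^{-1}A\,e(g,D/\lambda)Lu_0+O_{L^2}(C E_0).$$
The operators $(1-\Pi)A$ and $(1-\vartheta(D/2\lambda))A$ are $O(\lambda^{-\infty})$ between the Lebesgue spaces involved. Also, $\sigma=1/p+n(1/p-1/q)$. Theorem 2.3 and Bernstein's inequality now give $E\le CE_0$ and $\|v\|_{L^q}\le C\lambda^\sigma E_0$. This proves (7.2).

We now undo the rescaling (2.1). Then (7.2) holds under (1.2) for large $\lambda$. It holds for all $\lambda\ge1$ by the Sobolev inequality in the charts of Lemma 2.1.

### 7.3 Proof of Theorem 1.1

Let $\zeta=\lambda+i$ with $|\lambda|\ge1$, and let $u=(\Delta+\zeta^2)^{-1}f$ with $f\in L^2\cap L^{q'}$. The spectral theorem gives $\|u\|_{H^1_{|\lambda|}}\lesssim|\lambda|^{-1}\|f\|_{L^2}$. So (7.2), with $F_2=0$, bounds the resolvent from $L^2$ to $L^q$ by $C|\lambda|^{\sigma-1}$. Duality and integration by parts give
$$\|u\|_{L^2}\le C|\lambda|^{\sigma-1}\|f\|_{L^{q'}},\qquad\|\nabla u\|_{L^2}^2\lesssim\lambda^2\|u\|_{L^2}^2+\|f\|_{L^{q'}}\|u\|_{L^q}.$$
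Apply (7.2) again with $F_2=f$ and $F_1=(\lambda^2-\zeta^2)u$, and absorb $\|u\|_{L^q}$. This gives (1.3) for these $\zeta$. For $|\lambda|\le1$, it follows from the Sobolev inequality.

For $f,f'\in L^2\cap L^{q'}$, the function $\zeta^{1-2\sigma}\langle(\Delta+\zeta^2)^{-1}f,f'\rangle$ is holomorphic on $\operatorname{Im}\zeta\ge1$. It is bounded there, because the resolvent has $L^2$ norm at most $|\zeta|^{-1}$. The Phragmén–Lindelöf principle extends (1.3) from the boundary line to the half-plane. ∎

### 7.4 Proof of Theorem 1.2

For $q=p$, (1.4) is (7.2) with $F_2=0$. For $q<p$, interpolate with $L^2$. For $q>p$, write a cluster as $u=e^{\Delta/\lambda^2}(e^{-\Delta/\lambda^2}u)$ and use
$$\|e^{\Delta/\lambda^2}\|_{L^p\to L^q}\le C\lambda^{n(1/p-1/q)}.$$
This holds because the heat kernel is at most $Ct^{-n/2}$ for $t\le1$, by [LY] and the volume bound contained in Lemma 2.1.

Let $\mathcal P=\sqrt{-\Delta}$. Summing (1.4) over unit intervals gives
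$$\|\hat\vartheta(\tau-\mathcal P)f\|_{L^p}\le C\langle\tau\rangle^{1/p}\|\langle\tau-\mathcal P\rangle^{-2}f\|_{L^2}.$$
By the embedding $H^{1/2-1/p}(\mathbb R)\subset L^p(\mathbb R)$ and Minkowski's inequality,
$$\|\vartheta(t)e^{it\mathcal P}f\|_{L^p}^2\le C\int\langle\tau\rangle\|\langle\tau-\mathcal P\rangle^{-2}f\|_{L^2}^2\,d\tau\le C\|f\|_{H^{1/2}}^2.\qquad∎$$

## 8. Failure without a bound on the injectivity radius

We prove Theorem 1.3. The mechanism is alternating-gradient focusing [CLS]: an oscillating trace-free curvature confines nearby geodesics.

On $\mathbb T^n=\mathbb R^n/(2\pi\mathbb Z)^n$, set
$$g_j=e^{2U_j}dt^2+e^{-2U_j/(d-2)}dx^2,\qquad U_j=\kappa j^2\cos(jt)(x_1^2-x_2^2)f_j(|x|),$$
where $\kappa>0$ is small and fixed. The function $0\le f_j\le1$ equals $1$ near $0$, vanishes for $r\ge e^{-j}$, and satisfies $|rf_j'|+|r^2f_j''|\le j^{-3}$. It is obtained by spreading the transition over a long interval of $\log r$.

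The quantities $U_j$, $\partial U_j$ and $\partial_t\partial U_j$ are exponentially small in $j$. Also $\partial_x^2U_j=O(j^2)$ and $\Delta_xU_j=O(1/j)$. In view of the support of $f_j$, the metrics converge in every $W^{2,r}$ with $r<\infty$. In the Ricci tensor, the terms linear in $\partial_x^2U_j$ add up to
$$\Delta_xU_j\Big(-dt^2+\frac{dx^2}{d-2}\Big),$$
and all other terms are exponentially small. Hence $\|\mathrm{Ric}(g_j)\|_{L^\infty}\to0$.

Let $\Psi(s,w)$, $w\in\mathbb R^2$, solve
$$2i\partial_s\Psi+\Delta\Psi+2\kappa\cos s\,(w_1^2-w_2^2)\Psi=0$$
with normalized Gaussian data. The Hamiltonian is quadratic, so the position operators obey the Mathieu equations $w''=\pm2\kappa\cos s\,w$. Their monodromy has trace $2-8\pi^2\kappa^2+O(\kappa^3)$, which lies in $(-2,2)$. Thus $\||w|\Psi(s)\|_{L^2}$ is bounded uniformly in $s$.

Put $x''=(x_3,\dots,x_d)$ and
$$u=\vartheta(t)\vartheta(x)\,e^{i\lambda t}\,\Psi\big(jt,\sqrt{j\lambda}\,x_1,\sqrt{j\lambda}\,x_2\big)\,\vartheta(\sqrt\lambda\,x'').$$
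Fix $j$ and let $\lambda\to\infty$. The terms of order $j\lambda$ in $(\Delta_{g_j}+\lambda^2)u$ cancel, and
$$\|(\Delta_{g_j}+\lambda^2)u\|_{L^2}\le(C\lambda+O_j(1))\|u\|_{L^2},$$
with $C$ independent of $j$. A fixed proportion of the mass of $u$ lies in a set of measure $O(j^{-1}\lambda^{-d/2})$. For $2<q\le p$, Hölder's inequality gives
$$\|u\|_{L^q}\gtrsim j^{1/2-1/q}\lambda^{\sigma(q)}\|u\|_{L^2}.$$

Let $C_j$ be the best constant in (1.4). Decompose $u$ into unit spectral intervals and apply Cauchy–Schwarz, using
$$\sum_{l\ge1}l^{2\sigma(q)}\big(1+|l^2-\lambda^2|/\lambda\big)^{-2}\lesssim\lambda^{2\sigma(q)}.$$
We obtain $\|u\|_{L^q}\lesssim(C_j\lambda^{\sigma(q)}+O_j(1))\|u\|_{L^2}$. Therefore $C_j\gtrsim j^{1/2-1/q}$. ∎

## A. Appendix to section 3

### A.1 Proof of Lemma 3.1

Define a step function $c^j$ by holding the value of $c$ fixed until $c$ has moved by $2^{-j}$, and then restarting. There are $O(4^j)$ steps, and $\|c-c^j\|\le2^{-j}$. Take $c_0=c^0$ and $c_j=c^j-c^{j-1}$. ∎

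### A.2 Proof of Lemma 3.2

By Duhamel's formula and a linear change of variables, it suffices to treat $v=e^{it\Delta}f$.

Suppose first that $\hat f$ is supported in $B_1$ and $W$ in a cube of side $R$. Since $v$ has bounded space-time frequency, every unit cube $Q$ satisfies
$$\sup_Q|v|^2\lesssim\sum_{l\in\mathbb Z^n}\langle l\rangle^{-2n}\|v\|_{L^2(Q+l)}^2.$$
Translates of $v$ are solutions with the same norm. The lattice cubes with $\int_QW\le\Gamma/R$ therefore contribute $O(\Gamma)\|f\|_{L^2}^2$.

For dyadic $\alpha\in[1/R,1]$, a ball of radius $r$ contains $O(r^d/\alpha)$ lattice cubes with $\int_QW\sim\alpha\Gamma$. By (3.2), these cubes contribute at most
$$C_\kappa\Gamma\alpha^{1-2/n}R^{1-1/n+2\kappa}\|f\|_{L^2}^2.$$
We sum over $\alpha$ with $\kappa=1/(8n)$.

Next let $\hat f$ be supported in $B_{1/2}$, with $W$ arbitrary. Split $f$ by a Schwartz partition of unity at spatial scale $R$, with Fourier support in $B_{1/(2R)}$. For $t\le R$, each piece evolves into a function which decays rapidly away from a ball of radius $CR$. The previous estimates therefore sum in $\ell^2$.

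Finally, if $\hat f$ is supported in $B(\xi_0,1/2)$, a Galilean transformation reduces to this case and multiplies $\Gamma$ by $O(\langle\xi_0\rangle)$. Summing over a lattice of centers $\xi_0$ gives the bound in $H^n$. ∎

## B. Appendix to section 5

### B.1 Proof of Lemma 5.1

We drop the index $t$. Let $\Theta(x)=\int\psi(x+w)\psi(w)\,dw$ and $F=\varphi_{y'}-\varphi_y$. Then
$$SS^*\psi_z(x)=e^{i\lambda\varphi_y(x)}\Big(\frac\lambda{2\pi}\Big)^d\iint e^{i\lambda(F(x)-F(x'))}\Theta\Big(\frac{x-x'}{\ell_T}\Big)\ell_T^{-d/2}\psi\Big(\frac{x'-a}{\ell_T}\Big)dx'dy'.$$
By (5.1), $F=(y'-y)\cdot x+F_1$ with $\partial_xF_1=O_\ell(\delta|y-y'|)$. Replace $F_1$ by $\alpha F_1$, $0\le\alpha\le1$. At $\alpha=0$ the expression equals $\psi_z$, by Fourier inversion.

Differentiation in $\alpha$ produces a factor $O(\delta\Lambda|y-y'|)$, while integration by parts in $x'$ gives arbitrary decay in $\Lambda|y-y'|$. So $SS^*\psi_z-\psi_z$ is a bump of size $\delta$ at $z$. Consequently
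$$Z=(S^*S)^2-S^*S$$
has kernel $O(\delta\,\mathsf d^{-\nu})$, and the spectrum of $SS^*$ lies within $O(\delta)$ of $\{0,1\}$.

The same holds for the phases $\phi^0+\alpha(\varphi-\phi^0)$. By (5.3), the corresponding operators $SS^*$ are norm continuous in $\alpha$, and at $\alpha=0$ the operator is the identity. Hence the spectrum lies near $1$.

The function $h(w)=2/(1+\sqrt{1+4w})$ satisfies $h(u^2-u)=1/u$ for $u$ near $1$. Put $H=h(Z)$. Its power series gives the kernel bound, and $SHS^*=\mathrm{Id}$.

For the last assertion, let $|z|>5\delta$. If $\Pi\psi_z\ne0$, then $|a|\le2\delta+\ell$ and $|y|>5\delta$. On the support of $\psi_z$, (5.1) gives $|\partial_x\varphi_y|-2\delta\gtrsim|y|$. Nonstationary phase yields, for every $j$,
$$|\Pi\psi_z|\le C_{j,\delta}(\Lambda|y|)^{-j}\ell_T^{-d/2}\langle(x-a)/\ell_T\rangle^{-j}.$$
Cauchy–Schwarz and integration in $z$ show that $(1-1_5)S^*\Pi$ is negligible. ∎
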